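# Recurrence and the stochastic sea in a model of Fermi acceleration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a ball bouncing on an oscillating plate in the potential (height)$^\alpha$, in the static wall approximation. We prove Dolgopyat's conjecture that escaping orbits have zero measure for every $0<\alpha<1$. For $\alpha<2/5$ and every sufficiently large amplitude of a sinusoidal motion, we prove that the infinite phase space, outside a set of small finite area, is a single ergodic component. Almost every orbit in it has unbounded energy and returns to low energy infinitely often.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The static wall model is the area-preserving map
$$F(x,v)=\bigl(x+T(v+g(x)),\ v+g(x)\bigr).\tag{1}$$
Here $x\in\mathbb T$ is the phase of the plate at a collision, $v$ is the speed of the ball just before it, and $g$ is twice the velocity of the plate. The flight time is $T(v)=\lambda v^\gamma$, where $\gamma=2/\alpha-1$. Recording the speed just after the collision, as in [2, 3], gives a conjugate map.

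For a sinusoidal motion we rescale so that $g=\sin$. Then $\lambda$ is proportional to the $\gamma$-th power of the amplitude.

Write $z_n=(x_n,v_n)=F^nz$. An orbit is *escaping* if $|v_n|\to\infty$. It is *oscillatory* if $\liminf|v_n|<\limsup|v_n|=\infty$. The basic problem for weak potentials ($\gamma>1$) is to find the measures of the escaping, bounded and oscillatory sets.

### Previous results

For $\gamma=1$, Pustylnikov showed that the escaping set can have infinite measure (see [3]). For sinusoidal motion, Dolgopyat [1] proved that it is null if $\gamma>5$, and conjectured that it is null for all $\gamma>1$. The conjecture is stated for the map (1) in [3], where De Simoi proved it for $\gamma>2$. His method needs a critical set of finite area, and he notes that it cannot reach $\gamma\le4/3$.

In [2], De Simoi showed that the escaping set has Hausdorff dimension two. He found elliptic islands of period two at arbitrarily high energy for almost all amplitudes, and estimated their total area. He left the existence and abundance of oscillatory orbits open. I know of no earlier result giving a positive measure set of unbounded orbits for the sinusoidal model with any $\gamma>1$. For statistical results on finite time scales in a related model, see [4].

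On the torus, positive metric entropy of the standard map at large parameters was proved in 2026 by OpenAI [5]. Slijepčević [6] obtained an effective version with entropy $\log k+O(1)$. Those results concern a compact phase space and a bounded derivative.

### New results

**Theorem A.** *Let $g\in C^1(\mathbb T)$ have mean zero, with $g'\ne0$ almost everywhere. Let $T$ be $C^1$ on a half-line $(v_*,\infty)$. Suppose that, as $v\to\infty$, we have $T'(v)\to\infty$ and $T'(v+u)/T'(v)\to1$ uniformly for $|u|\le1$. Then the points whose forward orbit under (1) is defined and satisfies $v_n\to\infty$ form a null set.*

This proves Dolgopyat's conjecture for all $\gamma>1$ and all amplitudes. It also covers every nonconstant analytic motion of the plate.

To discuss oscillatory orbits one must define the map at low energy. We use the odd extension on $X=\mathbb T\times\mathbb R$:
$$g=\sin,\qquad T(v)=\lambda\operatorname{sgn}(v)|v|^\gamma .\tag{2}$$
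This map commutes with $z\mapsto-z$. Its quotient is an area-preserving map of the half-cylinder that agrees with the usual model whenever the outgoing speed is positive.

**Theorem B.** *Let $\gamma>4$. There are $\lambda_0,c>0$ such that, for every $\lambda\ge\lambda_0$, the map (1)–(2) has an invariant set $\Lambda$ with the following properties.*

1. *The area of $X\setminus\Lambda$ is at most $\lambda^{-c}$.*
2. *The restriction of $F$ to $\Lambda$ is conservative and ergodic with respect to area.*
3. *Almost every orbit in $\Lambda$ satisfies*
$$\liminf|v_n|\le1,\qquad \limsup|v_n|=\infty,\qquad \frac1n\sum_{j<n}v_j^2\to\infty,\qquad \frac1n\log\|DF^n\|\to\infty .$$

In this regime the escaping set is therefore null and the oscillatory set has infinite measure. The bounded orbits, including the elliptic islands of all periods, have finite total area. By [2], the complement of $\Lambda$ has positive area for almost every $\lambda$. For $\gamma=5$ the theorem applies to the real-analytic map
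$$(x,v)\mapsto\bigl(x+\lambda(v+\sin x)^5,\ v+\sin x\bigr).$$

Both theorems concern the static wall map. I do not prove Theorem B for small amplitudes or for $1<\gamma\le4$.

### Method and credit

Theorem A follows from a last-exit argument, in the spirit of the Kesten–Spitzer–Whitman and Atkinson recurrence theorems.

For Theorem B we follow the architecture of [5], as described in [6]. One views derivative products as a path in the hyperbolic plane, shows that cancellations are rare, decouples events across a "bridge" of fast growth, and balances losses across scales. The use of explicit covers and of a bootstrap at a fixed parameter comes from [6].

Here the measure is infinite, the expansion rates are unbounded, and the two sides of a cancellation may lie at very different energies. We prove the cancellation and bridge estimates in this setting. We balance the scales by an erosion argument that admits each energy at its own time scale, and we finish with a finite-time version of Hopf's argument. No result of [5, 6] is assumed.

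## 2. Proof of Theorem A

**Lemma 1.** *Take a sequence of $C^1$ graphs $v=\psi(x)$ over intervals of length $2\pi$, with $\inf\psi\to\infty$ and $\sup|\psi'|\to0$. Choose $z_0$ on the graph with $x_0$ uniformly distributed. For each fixed $N$, the law of $(x_0,\dots,x_N)$ tends to the uniform law on $\mathbb T^{N+1}$.*

*Proof.* The case $N=0$ is trivial, and we use induction. Let $J$ be a compact interval on which $g'\neq0$. Uniformly on $J$,
$$dx_1/dx_0=1+T'(\psi+g)(\psi'+g')=T'(\inf\psi)\,(g'+o(1)).$$
So, apart from a set of length $o(1)$, $J$ splits into intervals of length $o(1)$ on each of which $x_1$ runs over a full period with distortion $1+o(1)$.

The images of these pieces are graphs with slope $o(1)$ and height tending to infinity. The induction hypothesis applies to every sequence of such images, hence uniformly to all of them. Thus $(x_1,\dots,x_N)$ is asymptotically uniform on each piece, while $x_0$ is asymptotically constant there. Finite unions of intervals $J$ exhaust $\mathbb T$ in measure. ∎

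Let $\mathcal E$ be the escaping set, and define the last-exit set
$$L_V=\{z\in\mathcal E:\ v_0\le V<v_j\text{ for all }j\ge1\}.$$
For $V<V'$, send $z\in L_V$ to the last point of its orbit in $\{v\le V'\}$. This map takes values in $L_{V'}$ and is piecewise an iterate of $F$. It is injective, because $F$ is injective and an orbit meets $L_V$ at most once. Hence $\operatorname{area}(L_V)\le\operatorname{area}(L_{V'})$.

Points of $L_{V'}$ satisfy $V'-\|g\|_\infty\le v_0\le V'$ and $g(x_0)+\dots+g(x_j)\ge0$ for all $j$. Apply Lemma 1 to horizontal circles and let $V'\to\infty$. For every $N$ we obtain
$$\operatorname{area}(L_V)\le2\pi\|g\|_\infty\ \mathbb P\bigl(g(\omega_0)+\dots+g(\omega_j)\ge0\text{ for all }j\le N\bigr),$$
where the $\omega_i$ are independent and uniform on $\mathbb T$.

A nondegenerate centered random walk almost surely takes a negative value. So the right side tends to zero as $N\to\infty$, and each $L_V$ is null. Every escaping orbit meets $L_V$ for some integer $V$, so $\mathcal E$ is null. ∎

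It follows that the map (1)–(2) is conservative for every $\gamma>1$. Indeed, if $W$ is wandering and $Q$ is compact, then $\sum_n\operatorname{area}(W\cap F^{-n}Q)\le\operatorname{area}(Q)$. So almost every point of $W$ escapes to one of the two ends, and $W$ is null.

## 3. Expanded curves

From now on $F$ is given by (1)–(2), with $\gamma>4$ and $\lambda$ large. Constants $C,c>0$ do not depend on $\lambda$, the orbit or the time scale. The symbol $o(1)$ refers to $\lambda\to\infty$ and is uniform in the same sense.

With $K=T'(v+\sin x)\ge0$,
$$DF=\begin{pmatrix}1+K\cos x&K\\ \cos x&1\end{pmatrix}.\tag{3}$$
Put
$$M(z)=C_\gamma\lambda(2+|v+\sin x|)^{\gamma-1},$$
where $C_\gamma\ge1$ is chosen so that $M(z)$ bounds the derivatives of $F$ at $z$ of orders one to four.

The *weight* $w=\log M$ is $C$-Lipschitz and exceeds $\log\lambda$. Subscripts denote values along an orbit. Since $v$ changes by at most one per step,
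$$|w_i-w_j|\le C\log(2+|i-j|).\tag{4}$$
Define *clock times* by $t_0=0$ and $t_{j+1}=t_j+w_j$ for $j\in\mathbb Z$.

The involution $R(x,v)=(-x,v+\sin x)$ satisfies
$$RFR=F^{-1},\qquad \det DR=-1,\qquad w\circ R=w\circ F^{-1}.$$
It converts backward orbits into forward orbits with the same weights.

A *line* will mean a horizontal or vertical line, parametrized with unit speed. Let $\Gamma$ be a line or the $R$-image of a line. Set
$$z_j(s)=F^j\Gamma(s),\qquad e_j=z_j'(s),\qquad \nu_j=e_j^\perp/|e_j|^2,$$
so that $e_j\wedge\nu_j=1$. Area preservation gives
$$DF\,\nu_j=\nu_{j+1}+\sigma_je_{j+1},\qquad \sigma_j=(DF\,\nu_j)\wedge\nu_{j+1}.$$
Write $\Sigma_q=\sum_{0\le j<q}\sigma_j$.

Fix $\eta=10^{-5}$. Call $q\ge1$ a *hyperbolic time* at $s$ if
$$|e_j|\le10\,|e_q|\,e^{-(1-\eta)(t_q-t_j)}\qquad(0\le j<q).$$
We find such times with the following form of Pliss's lemma.

**(P)** *Let $\ell_j\ge0$ be a finite sequence and let $\eta'>0$. The indices $q$ for which $\ell_j+\dots+\ell_q>\eta'(w_j+\dots+w_q)$ for some $j\le q$ have total weight at most $\sum\ell_j/\eta'$.*

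To see this, remove a witnessing interval for the last such index and repeat to its left.

**Lemma 2.** *Let $q$ be a hyperbolic time at $s_0$. Put $M=M_q(s_0)$, $\beta=|e_q(s_0)|$ and $u=\pm\beta(s-s_0)$, with a suitable sign.*

*(a) For $|u|\le M^{1-5\eta}$ we have $|e_j(s)|=(1+o(1))|e_j(s_0)|$ for $j\le q$, and $\sum_{j<q}|z_j(s)-z_j(s_0)|=o(1)$.*

*(b) For $|u|\le100$ we have $z_q(s)=z_q(s_0)+(u,0)+O(M^{-1+2\eta})$, in $C^1$ as a function of $u$.*

*(c) For $|u|\le M^{1-5\eta}$ we have $|d^3\Sigma_q/ds^3|\le C\beta M^{-1+6\eta}$.*

*Proof.* Reparametrize by $u$. This divides $|e_j|$ by $\beta$ and multiplies $\sigma_j$ by $\beta^2$. Let $\Delta_j=e^{-(t_q-t_j)}$, evaluated at $u=0$. Then
$$\Delta_j\le|e_j(0)|\le10\Delta_j^{1-\eta}.$$

Work on the maximal interval around $0$, inside $|u|\le M^{1-5\eta}$, on which $\frac12\le|e_j(u)|/|e_j(0)|\le2$ for all $j\le q$. There the sum in (a) is $O(M^{-4\eta})$. Since $w$ is Lipschitz,
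$$\|DF^{i-j}(z_j(u))\|\le2\Delta_i/\Delta_j\qquad(j\le i\le q).$$

Let $2\le r\le4$, and suppose that $|z_j^{(r')}|\le C\Delta_j^{r'(1-\eta)}$ for $1\le r'<r$. The chain rule gives
$$z_{j+1}^{(r)}=DF\,z_j^{(r)}+O\bigl(M_j\Delta_j^{r(1-\eta)}\bigr),\qquad |z_0^{(r)}|\le C|e_0|^r .$$
Summing,
$$|z_{j+1}^{(r)}|\le C\sum_{i\le j}\frac{\Delta_{j+1}}{\Delta_i}\Delta_i^{r(1-\eta)}\le C\Delta_{j+1}\Delta_j^{r(1-\eta)-1}.$$
This continues the induction on $r$. It also shows that
$$|e_i^{(r)}|\le C|e_i(0)|\,\Delta_j^{r(1-2\eta)}\qquad(j<q,\ \ i\in\{j,j+1\},\ \ 1\le r\le3).\tag{5}$$

Since $\Delta_j\le C/M$ for $j<q$, the case $r=1$ gives $|e_i(u)-e_i(0)|=o(1)|e_i(0)|$. So the maximal interval is the whole range, which proves (a). The vertical component of $e_q(0)$ is at most $2|e_{q-1}(0)|\le CM^{-1+\eta}$, and (b) follows from (5).

Finally, each differentiation of one of the three factors $DF(z_j)$, $\nu_j$, $\nu_{j+1}$ improves its bound by a factor $C\Delta_j^{1-2\eta}$. Hence
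$$|\sigma_j'''|\le CM_j\Delta_j^{-1}\Delta_{j+1}^{-1}\Delta_j^{3-6\eta}\le C\Delta_j^{1-6\eta}.$$
Summing over $j<q$ and returning to the parameter $s$ gives (c). ∎

Suppose that $q$ is a hyperbolic time and that $|e_{q+1}|\ge M^{1-\eta}|e_q|/10$. Then (3) and Lemma 2(b) give $K_q|\cos x_q|\ge cM^{1-\eta}$. Therefore
$$|\cos x_q|,\ |v_{q+1}|\ge cM^{-\eta},\qquad x_{q+1}'=K_q\cos x_q\cdot x_q'\,\bigl(1+O(M^{-1+3\eta})\bigr).\tag{6}$$

## 4. Cancellations are rare

**Proposition 3.** *There are $\varepsilon_0,c>0$ with the following property. For $n>0$, let $\mathcal C_n$ be the set of $z$ with $w(z)\le n^{3/4}$ for which there are integers $a<0<b$ and a unit vector $\zeta$ satisfying*
$$|t_a|,\ t_b\le(1+\varepsilon_0)n,\qquad |DF^a(z)\zeta|,\ |DF^b(z)\zeta|\le e^{-(1-\varepsilon_0)n}.$$
*Then $\operatorname{area}(\mathcal C_n)\le e^{-cn}$.*

*Proof.* The set is empty unless $n\ge(\log\lambda)^{4/3}$. By (4), all weights below are $o(1)n$.

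Each $z\in\mathcal C_n$ lies on a line making an angle at least $\pi/4$ with $\zeta$. The region $\{w\le n^{3/4}\}$ is covered by $e^{o(1)n}$ unit squares. By Fubini's theorem, it suffices to fix a unit segment of a line $\Gamma$ and show that the set $E$ of such parameters on it has length at most $e^{-cn}$.

**Step 1: an identity between the two legs.** For each $s\in E$ choose $a,b,\zeta$, and rescale $\zeta$ so that $e_0\wedge\zeta=1$. The forward leg is the orbit of $(\Gamma,\zeta)$ for $b$ steps. The reversed leg is the forward orbit of $(R\Gamma,-DR\,\zeta)$ for $|a|$ steps, and we mark its data with tildes. The two legs play symmetric roles.

Write $\zeta_j=DF^j\zeta=\nu_j+\xi_je_j$. Then $\xi_q=\xi_0+\Sigma_q$. Define $\sigma_*$ by $-DR\,\nu_0=\tilde\nu_0+\sigma_*\tilde e_0$. It has bounded derivatives, and $\xi_0+\tilde\xi_0=\sigma_*$. Hence
$$\xi_q+\tilde\xi_p=\Sigma_q+\tilde\Sigma_p+\sigma_* .\tag{7}$$
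The right side is a $C^3$ function of $s$ that does not involve $\zeta$.

Define the loss at step $j$ by
$$\ell_j=\Bigl(w_j-\log\frac{|e_{j+1}|}{|e_j|}\Bigr)+\Bigl(w_j-\log\frac{|\zeta_j|}{|\zeta_{j+1}|}\Bigr).$$
Both brackets are nonnegative. Since $|e_b||\zeta_b|\ge1$, the total loss is at most $C\varepsilon_0n$.

Call $q\in[1,b)$ *regular* if $\ell_j+\dots+\ell_q\le\frac\eta3(w_j+\dots+w_q)$ for all $j\le q$. By (P), the other steps have total weight at most $C\varepsilon_0n$. The same holds on the reversed leg.

A regular $q$ is a hyperbolic time and satisfies (6). Also $|\zeta_{q+1}|\le M_q^{-1+\eta}|\zeta_q|$. By the second row of (3), the direction of $\zeta_q$ is then within $O(M_q^{-1+\eta})$ of the direction of $(1,-\cos x_q)$. Now $\xi_q|e_q|^2$ is the cotangent of the angle from $e_q$ to $\zeta_q$, so
$$\xi_q|e_q|^2=-\sec x_q+O(M_q^{-1+4\eta}).\tag{8}$$

**Step 2: marks confine the parameter.** Put $\kappa=10^{-3}$ and $h_j=\log|e_j|$. Let $q$ and $p$ be regular on the forward and reversed legs respectively, with $w_q\le1.01\tilde w_p$. Write $M=M_q$.

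Call the pair $(q,p)$ *matched* if $|\tilde h_p-h_q|\le\kappa\tilde w_p$ and $\tilde w_p\le21w_q$. In that case let $x,y$ be the positions $x_q,\tilde x_p$, ordered so that $|x'|\ge|y'|$, and put $\rho=y'/x'$. Then $M^{-0.03}\le|\rho|\le1$. For a polynomial $Q$ of degree at most two, let
$$f_Q(u)=Q(u)\cos(x+u)\cos(y+\rho u)+\cos(y+\rho u)+\rho^{-2}\cos(x+u).$$
Call the matched pair *resonant* if $\sup_{|u|\le10}|f_Q|\le M^{-1/2}$ for some such $Q$.

The pair $(q,p)$ is a *mark* if it has one of the following three types.

- **Type I:** $\kappa\tilde w_p\le\tilde h_p-h_q\le(1-\kappa/2)\tilde w_p$.
- **Type II:** it is matched and not resonant.
- **Type III:** $|\sin x_q|\le M^{-1/8}$.

Put $\beta=|x'|$ for type II and $\beta=|e_q|$ otherwise.

*Claim. If $(q,p)$ is a mark at $s_0$, then the parameters $s\in E$ with $|s-s_0|\le1/\beta$ at which it is a mark of the same type are covered by $C$ intervals of length $M^{-\eta}/\beta$.*

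We use an elementary fact. Suppose $f\not\equiv0$ solves a monic linear differential equation of order $d\le16$ with bounded constant coefficients. Then the set
$$\{|u|\le1:\ |f(u)|\le\delta\textstyle\sup_{[-10,10]}|f|\}$$
is covered by $C$ intervals of length $C\delta^{1/d}$. Indeed, the norm of $(f,\dots,f^{(d-1)})$ is comparable to the supremum at every point, and $f^{(d)}$ is bounded by a multiple of it. So $[-1,1]$ splits into boundedly many intervals, on each of which one derivative of order less than $d$ has size at least $c\sup|f|$. The usual van der Corput sublevel bound applies on each of them.

Set $u=\pm\beta(s-s_0)$. For type III, the claim follows from Lemma 2(b).

For type I, Lemma 2(c) applies to both legs on $|u|\le1$. It shows that $\beta^2$ times the right side of (7) has third $u$-derivative $O(M^{-\kappa/3})$. At marked parameters, (6) and (8) give $\beta^2\tilde\xi_p=O(M^{-\kappa})$. Thus, for a single quadratic $Q$, these parameters satisfy
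$$1+Q(u)\cos(x_q(s_0)+u)=O(M^{-\kappa/3}).$$
The left side has supremum at least one on $[-10,10]$ and solves an equation of order seven. The claim follows because $\kappa/21>\eta$.

For type II, Lemma 2 and (7)–(8) show in the same way that the marked parameters satisfy
$$Q(u)+\sec(x+u)+\rho^{-2}\sec(y+\rho u)=O(M^{-0.9})$$
for a single quadratic $Q$, with $x,y,\rho$ evaluated at $s_0$. So $f_Q(u)=O(M^{-0.9})$ there, while $\sup|f_Q|>M^{-1/2}$. The function $f_Q$ solves an equation of order 16 with frequencies $\pm1$, $\pm\rho$ and $\pm1\pm\rho$. This proves the claim.

**Step 3: there are many marks.** Fix $s\in E$. For a level $h\in[1,n/2]$, let $j=j(h)$ be the first index with $h_{j+1}>h$. Define $\tilde\jmath$ in the same way on the reversed leg.

Call $h$ *good* if the steps $j-5,\dots,j+5$ are regular, $h$ is at distance at least $w_j/10$ from both $h_j$ and $h_{j+1}$, and the same holds on the reversed leg.

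The levels with a given $j(h)$ have length at most $w_j$. The steps that occur have total weight at most $n/2+C\varepsilon_0n$. So the levels that are not good have length at most $n/5+C\varepsilon_0n$. For small $\varepsilon_0$, the good levels have length at least $n/4$. After exchanging the legs if necessary, those with $w_j\le\tilde w_{\tilde\jmath}$ have length at least $n/8$.

We show that each such level gives a mark with $0\le q-j\le3$ and $|p-\tilde\jmath|\le5$. If $\tilde w_{\tilde\jmath}\ge20w_j$, then $(j,\tilde\jmath+1)$ has type I.

Otherwise, for $q=j,\dots,j+3$, let $p(q)$ be the least $p\ge\tilde\jmath-2$ with $\tilde h_p\ge h_q-\kappa\tilde w_p$. A regular step raises $h_i$ by between $(1-\eta)w_i$ and $w_i$. Hence $\tilde\jmath-2<p(q)\le\tilde\jmath+5$, and $(q,p(q))$ either has type I or is matched. It remains to treat the case where all four pairs are resonant.

Consider one resonant pair, and put $\delta=M^{-1/2}$. At two consecutive zeros of $\cos(x+u)$ we have $|\cos(y+\rho u)|\le\delta$. So $\rho$ is within $O(\delta)$ of an integer. Since $M^{-0.03}\le|\rho|\le1$, it follows that
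$$|\rho|=1+O(\delta),\qquad \cos(y+\rho u)=\pm\cos(x+u)+O(\delta).$$
The polynomial $Q$ is bounded where $|\cos(x+u)|\ge1/2$, and hence on $[-10,10]$. The plus sign would give
$$\cos(x+u)\bigl(Q(u)\cos(x+u)+2\bigr)=O(\delta),$$
which fails where $|\cos(x+u)|$ is a small positive constant. So the sign is minus. For some $r_q\in\{\pm1\}$ we therefore have
$$\tilde x_p'/x_q'=r_q+O(\delta),\quad \cos\tilde x_p=-\cos x_q+O(\delta),\quad \sin\tilde x_p=-r_q\sin x_q+O(\delta).\tag{9}$$

In particular $\tilde h_{p(q)}=h_q+o(1)$ for all four pairs. Comparing the gains of single steps gives $p(q+1)=p(q)+1$. Then (6) and (9) give, for $q=j,j+1,j+2$,
$$r_{q+1}=-r_q\,\frac{\tilde K_{p(q)}}{K_q}\bigl(1+O(M^{-1/2+\eta})\bigr).$$
The twists are positive, so the signs $r_q$ alternate. Moreover $K_q=\gamma\lambda|v_{q+1}|^{\gamma-1}$ and $|v_{q+1}|\le CM^{1/3}$. Thus there are signs $\omega_q$ with
$$\tilde v_{p(q)}=\omega_qv_q+O(M^{-1/7})\qquad(q=j+1,j+2,j+3).$$

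Since $v_{q+1}-v_q=\sin x_q$ on each leg, the last relation in (9) gives
$$(\omega_{q+1}+r_q)v_{q+1}=(\omega_q+r_q)v_q+O(M^{-1/7})\qquad(q=j+1,j+2).$$
These velocities have size at least $cM^{-\eta}$ by (6), so $\omega_{q+1}=\omega_q$. Because $r_q$ alternates, one of the two values of $q$ has $r_q=\omega_q$. For that value $\sin x_q=O(M^{-1/7})$, which is a mark of type III.

**Step 4: counting.** To the mark obtained from $h$, attach the integers $m=\lceil\log\beta\rceil$ and $k=\lfloor\eta w_q\rfloor$. Then
$$[m,m+k]\subset[h-10w_j,\ h+10w_j].$$
By Vitali's covering lemma we can select increasing levels whose marks satisfy
$$m_{i+1}\ge m_i+k_i,\qquad \sum k_i\ge cn .$$
Their number is at most $Cn/\log\lambda$.

Record whether the legs were exchanged, and record the values of $j,\tilde\jmath,m,m+k$ for the selected levels. These form four nondecreasing integer sequences in $[0,n]$. Record also $q-j$, $p-\tilde\jmath$ and the type, each of which takes boundedly many values. There are $e^{o(1)n}$ possible records.

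Fix a record. By the claim, in any interval of length $e^{-m_i}$ the parameters with this record are covered by $C$ intervals of length $e^{-m_i-k_i}$. Applying this successively, their total length is at most
$$\prod_i Ce^{-k_i}\le e^{-cn+o(1)n}.$$
Summing over the records completes the proof. ∎

## 5. The shortfall of growth

Let $Y=\{(z,\theta):0\le\theta<w(z)\}$ be the suspension of $F$. Denote its flow by $\phi_t$, its projection by $\pi:Y\to X$, and its invariant measure by $\mu=\text{area}\times d\theta$. For a given $y\in Y$, write $w(t)=w(\pi\phi_ty)$. By (4),
$$|w(t)-w(t')|\le C\log(2+|t-t'|).$$

View $SL_2(\mathbb R)/SO(2)$ as the hyperbolic plane, with distance $\log\|A^{-1}B\|$. For $y=(z,\theta)$, draw the path that is at $[DF^j(z)^{-1}]$ at time $t_j-\theta$ and moves along geodesics at constant speed in between. This path is 1-Lipschitz.

Let $d(a,b)$ be the distance between its positions at times $a$ and $b$. The *shortfall* on $I=[a,b]$ is
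$$S(I)=S(a,b)=b-a-d(a,b).$$
It satisfies $0\le S(I)\le|I|$. It is superadditive, increasing under inclusion, and 2-Lipschitz in each endpoint. Replacing $y$ by $\phi_ty$ translates time.

The Gromov product $(a|b)_t=\frac12\bigl(d(t,a)+d(t,b)-d(a,b)\bigr)$ satisfies
$$S(a,b)=S(a,t)+S(t,b)+2(a|b)_t\qquad(a\le t\le b).$$
Hyperbolicity of the plane [8] gives an absolute constant $\delta_{\mathbb H}$ such that
$$(a|b)_t\ge\min\{(a|a')_t,\ (a'|b)_t\}-\delta_{\mathbb H}\tag{10}$$
for any four times.

**Lemma 4.** *There is an absolute constant $b_0$ with the following properties.*

*(a) Let $t\in J=[a,a']$, $b\ge b_0$ and $B=[t-b,t+b]\cap J$. Suppose $S(B)\le b/5$. Suppose also that $S(I)\le|I|/10$ for every $I\subset J$ with endpoint $t$ and $|I|\ge b$. Then*
$$S(J)\le S(a,t)+S(t,a')+S(B)+C.$$

*(b) Let $n$ be large, $\varepsilon_1\le10^{-3}$ and $|J|\ge n$. If $S(I)\le\varepsilon_1|I|$ for all $I\subset J$ with $n\le|I|\le3n$, then $S(J)\le(\varepsilon_1+C/n)|J|$.*

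*Proof.* (a) Put $a_i'=\min(t+2^ib,a')$. If $a_i'<a'$, the hypothesis gives $(a_i'|a_{i+1}')_t\ge0.85\cdot2^ib$. Iterating (10), either $a_0'=a'$ or
$$(a_0'|a')_t\ge\min_i\bigl(0.85\cdot2^ib-(i+1)\delta_{\mathbb H}\bigr)\ge b/2 .$$
The same holds for $a_0=\max(t-b,a)$. Hence
$$\min\{b/2,\ (a|a')_t\}-2\delta_{\mathbb H}\le(a_0|a_0')_t\le S(B)/2\le b/10 .$$
For large $b_0$ this gives $2(a|a')_t\le S(B)+4\delta_{\mathbb H}$.

(b) We prove $S(J)\le\varepsilon_1|J|+C_1(|J|/n-1)$ by induction on $\lfloor|J|/n\rfloor$. It holds if $|J|\le3n$. Otherwise let $J_0$ be the initial subinterval of length $3n$.

The subintervals of $J_0$ with $S(I)>|I|/10$ cover a length at most $20S(J_0)<n$. This follows from superadditivity and a subcover of multiplicity two. Choose $t$ in the middle third of $J_0$ outside their union.

Part (a) applies at $t$ with $b=b_0$. Indeed, intervals of length at most $n$ with endpoint $t$ lie in $J_0$, and longer ones are controlled by induction. Cutting at $t$ therefore costs at most a constant $C_1$. Both pieces have length at least $n$, which closes the induction. ∎

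## 6. Two measure estimates

The first estimate says that fast growth decouples the two ends of an orbit segment.

**Proposition 5.** *There are $\varepsilon_0,C>0$ such that, for all $t>0$ and all Borel sets $A,B\subset Y$,*
$$\mu\{y\in A:\ \phi_ty\in B,\ S(0,t)\le\varepsilon_0t,\ w(0)\le t^{3/4}\}\le C\mu(A^+)\mu(B^+).$$
*Here $A^+$ is the preimage under $\pi$ of the open $e^{-t/10}$-neighborhood of $\pi A$.*

*Proof.* Let $y=(z_0,\theta)$ be in the event, and let $z_N=\pi\phi_ty$ be the point reached at time $t$. All weights involved are $o(1)t$.

Choose a line $\Gamma$ through $z_0$ whose direction is expanded in $N$ steps by at least half the maximal factor. Choose a line $\tilde\Gamma$ through $Rz_N$ in the same way.

Call $j$ a *junction* if $t/4\le t_j\le3t/4$, the times $j-1,j,j+1$ are hyperbolic for $\Gamma$, and the times $l-1,l$ are hyperbolic for $\tilde\Gamma$, where $l=N-j$. By (P), the junctions have total weight at least $t/4$ if $\varepsilon_0$ is small.

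For given $z_0$ and $N$, the admissible $\theta$ have length at most $\min(w_0,w_N)$, and $|t_N-t|\le w_0+w_N$. So the measure of the event is at most
$$\frac4t\sum\int_{G}w_j\min(w_0,w_N)\,dz_0 .\tag{11}$$
The sum is over $j,l$ and the four choices of directions. The set $G$ consists of the $z_0$ that occur with those data.

Fix the data. Label each line by the coordinate that is constant on it. The map sending $z_0$ to the labels of $(\Gamma,\tilde\Gamma)$ has Jacobian
$$\mathcal J=|e_j\wedge DR\,\tilde e_l|\asymp|e_j|\,|\tilde e_l|\,|\cos x_j|.\tag{12}$$
The equality follows from area preservation. The comparison follows from Lemma 2(b) and the bound $|\cos x_j|\ge cM^{-\eta}$ of (6), where $M=M_j$.

By the area formula, we may integrate over pairs of lines and sum with weight $1/\mathcal J$ over their *connections*. These are the pairs $(s,\tilde s)$ with $\Gamma(s)\in G$ and $F^j\Gamma(s)=RF^l\tilde\Gamma(\tilde s)$.

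Center two boxes at each connection. The small box has half-widths $1/|e_j|$ and $1/|\tilde e_l|$. The large box has half-widths $1/|e_{j-1}|$ and $1/|\tilde e_{l-1}|$. By Lemma 2(a), intersecting boxes of the same kind have the same dimensions up to a factor $1+o(1)$.

The small boxes have bounded overlap. Indeed, connections whose small boxes share a point are intersections of two fixed arcs of bounded length. These arcs have slopes $O(M^{-1+2\eta})$ and $-\cos x+O(M^{-1+2\eta})$. They meet at most once on each component of $\{|\cos x|\ge cM^{-\eta}\}$.

Let $P$ be a large box. On its dilate $4P$, Lemma 2(b) at the times $j-1$ and $l-1$ gives, in normalized parameters,
$$\tilde v_l-v_j=\Psi+O(M^{-1+2\eta}),\qquad \Psi=\text{const}+\sin(\tilde x_{l-1}+\tilde u)-\sin(x_{j-1}+u).$$
Here $x_{j-1}$ and $\tilde x_{l-1}$ are evaluated at the center of $P$. At a connection, $\tilde v_l-v_j=\sin x_j$. So for any connection in $3P$, we have $1-\Psi^2\asymp\cos^2x_j$ throughout its small box.

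Put $\varphi(r)=(1-r^2)^{-1/2}\mathbf 1_{|r|<1}$. By (12) and Young's inequality,
$$\sum_{\text{connections in }3P}\frac1{\mathcal J}\le C\int_{4P}\varphi(\Psi)\le C|P|\,\|\varphi*\varphi*\varphi\|_\infty\le C|P|\,\|\varphi\|_{3/2}^3\le C|P|.$$

Choose a maximal disjoint family of large boxes. Their threefold dilates contain all connections. Their half-widths are at most $e^{-t/5}$, so on each of them
$$z=\Gamma(s)\in\pi A^+,\qquad z'=R\tilde\Gamma(\tilde s)\in\pi B^+ .$$
By Lemma 2, the weights and clock times up to the junction vary by $O(1)$ on each $3P$. Consequently (11) is at most
$$\frac Ct\int_{\pi A^+}\int_{\pi B^+}\min(w(z),w(z'))\sum_{j,l}w_j(z)\,dz'\,dz,$$
where the sum is restricted by
$$t_{j+1}(z)\le t,\qquad |t_j(z)+t_l(Rz')-t|\le2(w(z)+w(z')).$$
For each $j$ there are at most $C(w(z)+w(z'))$ values of $l$, and $\sum_jw_j(z)\le t$. The expression is therefore at most
$$C\int_{\pi A^+}\int_{\pi B^+}w(z)w(z')\,dz'\,dz=C\mu(A^+)\mu(B^+).\qquad∎$$

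The second estimate controls each energy at the time scale where it enters the induction.

**Lemma 6.** *For every $\varepsilon_1>0$ and $\Theta\ge1$ there is $c>0$ such that, for large $\lambda$ and all $n\ge(\log\lambda)^{3/2}$,*
$$\mu\{\tfrac12n^{2/3}\le w(0)\le\Theta n^{2/3},\ \ S(-\Theta n,\Theta n)>\varepsilon_1n\}\le e^{-cn^{2/3}}.$$

*Proof.* The time window is covered by a fixed number $r\le Cn^{1/3}$ of consecutive steps, with weights between $n^{2/3}/3$ and $2\Theta n^{2/3}$. Up to a factor polynomial in $n$, it suffices to bound the area of the initial points of such segments with $t_r-\log\|DF^r\|>\varepsilon_1n$.

For a small $\vartheta>0$, call a point *critical* if
$$|\cos x|\le M^{-1/3}\quad\text{or}\quad|v+\sin x|\le M^{-\vartheta}.$$
Since $(\gamma-1)/3>1$, the critical points with $w\ge n^{2/3}/3$ have area at most $Ce^{-cn^{2/3}}$. We may thus discard the segments containing a critical point.

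At a noncritical point, $K\ge cM^{1-\gamma\vartheta}$. By (3), a vector of slope at most $M^{-1/2}$ is expanded by a factor comparable to $K|\cos x|$, and its image has slope $O(1/K)$. Along a noncritical segment, therefore,
$$t_r-\log\|DF^r\|\le Cr+\gamma\vartheta\,t_r+\sum_{j<r}\log|\sec x_j| .\tag{13}$$
Since $t_r\le Cn$, for small $\vartheta$ the last sum must exceed $\varepsilon_1n/2$.

Consider graphs over intervals of length $2\pi$ with slope at most $M^{-1/2}$. Let $\Xi_r$ be the supremum over these graphs of
$$\int\prod_{j<r}|\sec x_j|^{1/2}\,dx_0,$$
where the integral is restricted to noncritical segments.

Each noncritical point of such a graph lies in a subarc of length comparable to $1/(K|\cos x|)$ whose image is again such a graph. On this subarc, $K$ and $\cos x$ vary by a factor $1+o(1)$. A cover by these subarcs with bounded overlap gives
$$\Xi_r\le C\,\Xi_{r-1}\int_{\mathbb T}|\sec x|^{1/2}dx .$$
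Thus $\Xi_r\le C^r$.

By Markov's inequality, the remaining initial points have length at most $C^re^{-\varepsilon_1n/4}$ on each horizontal circle. The relevant heights have total length at most $e^{Cn^{2/3}}$, and the lemma follows. ∎

## 7. Growth at all time scales

**Proposition 7.** *There is a set $\mathcal K\subset Y$ with $\mu(\mathcal K)\le\lambda^{-c}$ such that, for $y\notin\mathcal K$,*
$$S(I)\le\tfrac{\eta}{50}|I|\qquad\text{whenever }0\in I\text{ and }|I|\ge(2w(0))^{3/2}.$$

We follow the interfaces between fast and slow stretches of an orbit as the scale increases. Short fast stretches between slow ones are rare by Proposition 5. Short slow stretches disappear at the next scale by Proposition 3. A long slow stretch loses a definite part of its core at each end. These losses telescope, which bounds the measure of the interfaces summed over all scales.

### 7.1. Definitions

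Take $\varepsilon_0$ small enough for Propositions 3 and 5. Put
$$\varepsilon=\frac{\min(\varepsilon_0,\eta)}{100},\qquad \varepsilon'=\frac{\varepsilon^2}{10},\qquad \varepsilon''=\frac{\varepsilon'}{12},\qquad D=\frac1\varepsilon,$$
and fix an integer $L\ge10D/\varepsilon'$. Define
$$n_k=L^k(\log\lambda)^{3/2},\qquad \delta_k=n_k^{-1/4},\qquad W_k=[-2Dn_{k+1},\,2Dn_{k+1}].$$
When $k$ is fixed we write $n=n_k$ and $N=n_{k+1}$.

The functions
$$\overline S_k(t)=\max\Bigl\{\frac{S(I)}{|I|}:\ I\subset[t-2n,t+2n],\ |I|\ge n\Bigr\},\qquad \underline S_k(t)=\frac{S(t,t+n)}n$$
are continuous, and $\underline S_k\le\overline S_k$. Hence the closed sets
$$U_k=\{\overline S_k\ge\varepsilon-\delta_k/2\},\qquad V_k=\{\underline S_k\le\varepsilon+\delta_k/2\}$$
cover $\mathbb R$. Call a time in $U_k\cap V_k$ a *$k$-interface*. By connectedness, an interval that meets both sets contains one.

Since $\delta_{k+1}\le\delta_k/4$, Lemma 4(b) and superadditivity give, respectively:

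**(i)** If $\overline S_{k+1}(t)\ge\varepsilon-\delta_{k+1}$, then $U_k$ meets $[t-2N,t+2N]$.

**(ii)** If $\underline S_{k+1}(t)\le\varepsilon+\delta_{k+1}$, then $V_k$ meets $[t,t+N]$.

The *core* $Z_k$ is the set of $t$ such that $U_k$ meets both
$$[t-(D+10)n,\ t-10n]\quad\text{and}\quad[t+10n,\ t+(D+10)n].$$
We also regard $Z_k$ as the subset of $Y$ on which time $0$ has this property.

Let $Y_k=\{w(0)\le n_k^{2/3}\}$. It has finite measure, and $Y_0$ is empty. Define
$$A_k=\{y\in Y_k:\ \overline S_k(t)\ge\varepsilon-\delta_k\text{ and }\underline S_k(t)\le\varepsilon+\delta_k\text{ for some }t\in[0,n]\},$$
$$B_k=\{y\in Y_k:\ \overline S_k(t)\ge\varepsilon'\text{ for some }t\in[0,n]\}.$$
Call $y$ *$k$-low* if $w(0)<\frac12n_k^{2/3}$. In that case $w(t)\le\frac34n_k^{2/3}$ throughout $2W_k$.

### 7.2. The exceptional set

Let
$$E_k=\{y\in Y_{k+1}:\ y\text{ is not }k\text{-low and }S(2W_k)>\varepsilon''n\}.$$
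Let $\Omega_k$ consist of $E_k$ and the $k$-low points for which one of the following holds.

**(C)** We have $\pi\phi_\tau y\in\mathcal C_{\varepsilon N/10}$ for some $\tau\in W_k$.

**(B)** There are a $k$-interface $\tau\in W_k$ and a time $\tau'\in W_k$ such that $|\tau-\tau'|\ge Dn$, $\overline S_k(\tau')\ge2\varepsilon'$, and the shortfall between them is at most $10\varepsilon|\tau-\tau'|$.

We claim that
$$\mu(\Omega_k)\le C\mu(A_k)\mu(B_k)+e^{-cn_k^{2/3}}.\tag{14}$$
Lemma 6 bounds $E_k$. Proposition 3 and a union bound handle (C).

For (B), round $\tau$ and $\tau'$ down to multiples of $n$. There are boundedly many resulting pairs. Their separation $t$ is at least $(D-1)n$, and the shortfall between them is at most $\varepsilon_0t$.

Apply Proposition 5, in the appropriate order, to the following two events, each intersected with $\{w(0)\le\frac34n^{2/3}\}$:

- there is a $k$-interface in $[0,n]$;
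- $\overline S_k\ge2\varepsilon'$ somewhere in $[0,n]$.

Moving the base point by $e^{-t/10}\le e^{-100n}$ changes the orbit and the derivative products by at most $e^{-n}$ for clock times in $[-4n,4n]$. Moving within the fiber shifts time by $O(n^{2/3})$. Together these change $\overline S_k$ and $\underline S_k$ on $[0,n]$ by $O(n^{-1/3})<\delta_k/2$. So the enlarged events lie in $A_k$ and $B_k$. This proves (14).

### 7.3. Erosion

**Lemma 8.** *Let $y\in Y_{k+1}\setminus\Omega_k$.*

*(a) If $y\in Z_{k+1}$, then $y\in Y_k\cap Z_k$.*

*(b) If $y\in A_{k+1}$, then $\phi_ty\in(Y_k\cap Z_k)\setminus Z_{k+1}$ for a set of $t\in[-4N,4N]$ of length at least $\varepsilon'N/2$.*

*Proof.* If $y$ is not $k$-low, then $S(2W_k)\le\varepsilon''n$ and neither hypothesis can hold. So assume that $y$ is $k$-low. Let $H$ be the convex hull of $U_k\cap W_k$. Under either hypothesis, $H$ is nonempty by (i).

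An endpoint of a component of $\mathbb R\setminus U_k$ is a $k$-interface. By Lemma 4(b), intervals $I$ of length at least $n$ in the closure of that component have $S(I)\le2\varepsilon|I|$. Since (B) fails, we obtain:

**(iii)** Every closed subinterval of $H$ of length $Dn$ meets $U_k$.

**(iv)** We have $\overline S_k<2\varepsilon'$ at all times of $W_k$ at distance at least $Dn$ from $H$.

By (iii), a time in $H$ at distance at least $(D+10)n$ from both endpoints lies in $Z_k$. By (i), if $|t|\le4N$ and $t\in Z_{k+1}$, then $[t-8N,t+8N]\subset H$. These two facts prove (a).

For (b), let $t\in[0,N]$ witness that $y\in A_{k+1}$. By (i), $H$ meets $J=[t-2N,t+2N]$.

Suppose that $H\supset[t,t+N]$. By (ii) and (iii), the interval $[t,t+N]$ contains a $k$-interface. By (iii) it also contains a point of $U_k$ at distance at least $N/3$ from that interface. The shortfall between them is at most $S(t,t+N)\le2\varepsilon N$. This gives (B), a contradiction. So $H$ has an endpoint $\tau_*\in J$.

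Suppose next that $|H|<\varepsilon'N$. The $Dn$-neighborhood $H'$ of $H$ then has length at most $2\varepsilon'N$. By (iv) and Lemma 4(b), any subinterval of $J$ avoiding the interior of $H'$ has shortfall at most $13\varepsilon'N$.

Some $[a,b]\subset J$ has $S(a,b)\ge\varepsilon N/2$. It must contain a point $\tau\in H'$, and then
$$S(a,\tau),\ S(\tau,b)\le17\varepsilon'N,\qquad (a|b)_\tau\ge\varepsilon N/5 .$$
Put $m=\varepsilon N/10$. Then $[\tau-m,\tau+m]\subset[a,b]$, and both $(\tau-m|a)_\tau$ and $(\tau+m|b)_\tau$ are at least $m-17\varepsilon'N$. Using (10) twice, we get
$$d(\tau,\tau\pm m)\ge m-17\varepsilon'N,\qquad d(\tau-m,\tau+m)\le36\varepsilon'N .$$

Round these three times down to collision times, at a cost $O(n^{2/3})$. Let $\zeta$ be the unit vector most contracted by the backward derivative from $\tau$ to $\tau-m$. The forward derivative is this backward derivative followed by the derivative from $\tau-m$ to $\tau+m$. Hence both images of $\zeta$ have norm at most
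$$e^{-m+60\varepsilon'N}\le e^{-(1-\varepsilon_0)m}.$$
This gives (C), a contradiction.

Thus $|H|\ge\varepsilon'N$. By the two facts used for (a), the times in $H$ at distance between $\varepsilon'N/4$ and $3\varepsilon'N/4$ from $\tau_*$ lie in $Z_k\setminus Z_{k+1}$. The corresponding points lie in $Y_k$ because $y$ is $k$-low. ∎

Put $P_k=\mu(Y_k\cap Z_k)$. Lemma 8(a) gives
$$\mu\bigl((Y_k\cap Z_k)\setminus Z_{k+1}\bigr)\le P_k-P_{k+1}+\mu(\Omega_k).$$
By Lemma 8(b) and the invariance of $\mu$,
$$\mu(A_{k+1})\le\mu(\Omega_k)+\frac{16}{\varepsilon'}\bigl(P_k-P_{k+1}+\mu(\Omega_k)\bigr).$$
Write $Q_k=\sum_{j\le k}\mu(A_j)$. Since $P_0=Q_0=0$, summation yields
$$Q_{k+1}\le C\sum_{j\le k}\mu(\Omega_j).\tag{15}$$

### 7.4. Closing the induction

Let $\mathcal K_k$ be the union, over $j\le k$, of $E_j$ and the set of $j$-low points having a $j$-interface in $W_j$. Put $\varrho=\sum_je^{-cn_j^{2/3}}\le2\lambda^{-c}$. Covering $W_j$ by boundedly many intervals of length $n_j$ gives
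$$\mu(\mathcal K_k)\le C(Q_k+\varrho).\tag{16}$$

Call a time $\tau$ *$k$-sound* if, for some radius $b\in[n_0,n_k]$,

- $S(\tau-b,\tau+b)\le\varepsilon''b$, and
- $S(I)\le2\varepsilon|I|$ whenever $\tau\in I$ and $b\le|I|\le n_{k+1}$.

The $k$-sound times form a closed set.

*Claim. If $y$ is $(k+1)$-low and $y\notin\mathcal K_k$, then time $0$ is $k$-sound, with $b\le(2w(0))^{3/2}$.*

Let $i\le k$ be the last index for which $y$ is not $i$-low. Since $y\notin E_i$, we have $S(2W_i)\le\varepsilon''n_i$, so $U_i$ misses $W_i$.

Suppose $U_j$ misses $W_j$, where $i\le j<k$. Then (i) gives $0\notin U_{j+1}$. There is no $(j+1)$-interface in $W_{j+1}$, so $U_{j+1}$ misses $W_{j+1}$. Thus $U_j$ misses $W_j$ for all $i\le j\le k$. Lemma 4(b) at these scales proves the claim with $b=n_i$.

We now bound $\mu(B_k)$. Let $I$ be an interval with $n_k\le|I|\le4n_k$, and let $I^*$ be its set of times that are not $k$-sound. Let $\tau_1$ be the first $k$-sound time in $I$, with radius $b_1$. Inductively, let $\tau_{i+1}$ be the first $k$-sound time in $I$ at or after $\tau_i+b_i$. Then $\sum b_i\le2|I|$.

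By Lemma 4(a), cutting at $\tau_i$ costs at most $\varepsilon''b_i+C\le2\varepsilon''b_i$. The shortfall on $[\tau_i,\tau_i+b_i]$ is at most $\varepsilon''b_i$, and the rest of $I$ lies in $I^*$. Since $S$ is 2-Lipschitz in its endpoints,
$$S(I)\le6\varepsilon''|I|+2|I^*| .$$

For $y\in B_k$, it follows that the times in $[-2n_k,3n_k]$ that are not $k$-sound have length at least $\varepsilon'n_k/4$. All points in this time window are $(k+1)$-low. By the claim, the points at these times lie in $\mathcal K_k$. Invariance of $\mu$ and (16) give
$$\mu(B_k)\le C\mu(\mathcal K_k)\le C(Q_k+\varrho).$$

Combining this with (14) and (15),
$$Q_{k+1}\le C\varrho+CQ_k(Q_k+\varrho),\qquad Q_0=0 .$$
For large $\lambda$, induction gives $Q_k\le2C\varrho$ for all $k$.

Take $\mathcal K=\bigcup_k\mathcal K_k$. By (16), $\mu(\mathcal K)\le\lambda^{-c}$ after decreasing $c$. Every point is $(k+1)$-low for all large $k$, so the claim proves Proposition 7. ∎

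## 8. Proof of Theorem B

Define
$$G=\{z:\ \log\|DF^{-j}(z)\|\ge(1-\eta/4)|t_{-j}|\text{ for all }j\ge1\},\qquad \Lambda=\bigcup_{i\in\mathbb Z}F^iG .$$

### The complement of $\Lambda$ is small

Let $z\notin\Lambda$. Every collision time of its orbit is the right endpoint of an interval $I$ between collision times with $S(I)>\eta|I|/4$. Concatenating these intervals backwards gives arbitrarily long intervals ending at $t_0$ with the same property. By Proposition 7, the whole fiber over $z$ lies in $\mathcal K$. Hence
$$\operatorname{area}(X\setminus\Lambda)\le\mu(\mathcal K)\le\lambda^{-c}.$$

### The set $G$ has positive area in every strip of height $1/4$

Outside a set of area $o(1)$, the fiber over $z$ contains a point $(z,\theta)\notin\mathcal K$ with $\theta\le1$. Proposition 7 then gives the inequality defining $G$ whenever $|t_{-j}|\ge(2w)^{3/2}$.

There remain $O(w^{1/2})$ values of $j$. Fix a small $\vartheta>0$. By area preservation, outside a subset of the strip of area $O(wM^{-\vartheta})=o(1)$, all these backward iterates have $|\cos x|>M^{-\vartheta}$ and $|v+\sin x|>M^{-\vartheta}$. Then (13) gives the remaining inequalities.

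### Arcs through points of $G$

We show that for $z\in G$ and every $N\ge1$, the time $N$ is hyperbolic for a line through $z_{-N}$.

Put $\mathcal D_j=DF^{-j}(z)$ and $\tau_j=|t_{-j}|$. Let $f_j$ be a unit vector most contracted by $\mathcal D_j$. Since $\tau_{j+1}\le3\tau_j$ for $j\ge1$,
$$|f_j\wedge f_{j+1}|\le\frac{e^{\tau_{j+1}-\tau_j}}{\|\mathcal D_j\|\,\|\mathcal D_{j+1}\|}\le e^{-(2-\eta)\tau_j}.$$

One coordinate direction at $z_{-N}$ is expanded by at least $\|\mathcal D_N\|/2$. Its normalized image $e$ at $z$ satisfies $|e\wedge f_N|\le2\|\mathcal D_N\|^{-2}$. Hence $|e\wedge f_j|\le3e^{-(2-\eta)\tau_j}$ for $1\le j\le N$. It follows that $|\mathcal D_je|\le4e^{-(1-\eta)\tau_j}$, as required.

Call the image at time $N$ of the part $|u|\le10$ of this line an *$N$-arc* through $z$. By Lemma 2, it is a nearly horizontal graph covering a full period. The lengths of its first $N$ preimages have a bounded sum.

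### Ergodicity

Let $\chi=(1+v^2)^{-1}$ and $f\in C_c^1(X)$. The map is conservative by Section 2. Hopf's ratio ergodic theorem [7] says that both
$$\Phi_N^\pm=\frac{\sum_{i=0}^Nf\circ F^{\pm i}}{\sum_{i=0}^N\chi\circ F^{\pm i}}$$
converge almost everywhere to the same function $\Phi$, and that the denominators diverge. The function $\Phi$ is the conditional expectation of $f/\chi$ on the invariant sets, with respect to $\chi\cdot\text{area}$.

Take two equal or adjacent strips of height $1/4$, and let $G_1,G_2$ be their intersections with $G$. Suppose there are numbers $a<b$ and sets $A\subset G_1$, $B\subset G_2$ of positive area with $\Phi<a$ on $A$ and $\Phi>b$ on $RB$. By Egorov's theorem we may assume that the convergence, and the divergence of the denominators, are uniform on $A$ and $RB$.

The functions $f$ and $\chi$ are Lipschitz. So the sums defining $\Phi_N^-$ vary by $O(1)$ along an $N$-arc, and those defining $\Phi_N^+$ vary by $O(1)$ along its $R$-image.

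On an $N$-arc, $v$ is nearly constant. On its $R$-image, $v+\sin x$ is nearly constant. Therefore every $N$-arc through $A$ crosses the $R$-image of every $N$-arc through $B$ transversally, at a point with $|\sin x|\le0.6$. For large $N$ these crossings lie in
$$O_N=\{\Phi_N^+-\Phi_N^->(b-a)/2\}\cap\{|v|\le V\},$$
where $V$ is fixed.

For each $N$, choose one direction of lines that works for at least half of $A$, and discard the rest of $A$. Do the same for $B$. On each line $\Gamma$ of the first family, choose a maximal set of points of $F^{-N}A$ whose parameter intervals $|u|\le10$ are disjoint. By Lemma 2(a),
$$\sum\frac1{|e_N|}\ge c\,\operatorname{length}(\Gamma\cap F^{-N}A).$$
Do the same on each line $\tilde\Gamma$ of the second family.

For fixed $\Gamma$ and $\tilde\Gamma$, distinct pairs of chosen intervals give distinct crossings. As in (12), the map from a crossing to the labels of the two lines has nonzero Jacobian at most $C|e_N||\tilde e_N|$. The area formula gives
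$$\operatorname{area}(O_N)\ge c\,\operatorname{area}(A)\operatorname{area}(B)$$
for all large $N$. This contradicts $\Phi_N^+-\Phi_N^-\to0$ almost everywhere.

The same argument applies to $-f$. Hence $\Phi|_{G_1}$ and $(\Phi\circ R)|_{G_2}$ are almost everywhere equal to the same constant. Since $G$ has positive area in every strip, using equal and adjacent strips shows that $\Phi$ is almost everywhere constant on $G$. By invariance it is almost everywhere constant on $\Lambda$. The functions $f/\chi$ are dense in $L^1(\chi\cdot\text{area})$, so $F|_\Lambda$ is ergodic.

### Typical orbits

By conservativity and ergodicity, almost every orbit in $\Lambda$ visits any given subset of $\Lambda$ of positive area infinitely often. Apply this to $\Lambda\cap\{|v|\le1\}$ and to $\Lambda\cap\{|v|\ge V\}$ for integers $V$. This gives $\liminf|v_n|\le1$ and $\limsup|v_n|=\infty$.

Since $\Lambda$ has infinite area, the ratio ergodic theorem shows that almost every orbit spends a zero fraction of its time in each $\{|v|\le V\}$. Thus $\frac1n\sum_{j<n}v_j^2\to\infty$ and $t_n/n\to\infty$.

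Finally, almost every orbit in $\Lambda$ visits $\pi(Y\setminus\mathcal K)$. Proposition 7 then gives
$$\liminf_{n\to\infty}\frac{\log\|DF^n\|}{t_n}\ge1-\frac{\eta}{50},$$
so $\frac1n\log\|DF^n\|\to\infty$. This completes the proof of Theorem B. ∎
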